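# Expansive diffeomorphisms of simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed simply connected manifolds that carry expansive homeomorphisms. The maps are smooth and quasi-Anosov, so they remain expansive under $C^1$ perturbation. Examples exist on infinitely many simply connected 6-manifolds, and in every dimension $n\ge 18$. Moreover, every finite group is the fundamental group of a closed manifold with such a diffeomorphism.

## 1. Introduction

A homeomorphism $f$ of a compact metric space is *expansive* if there is $\varepsilon>0$ such that $\sup_{n\in\mathbb Z}d(f^nx,f^ny)>\varepsilon$ whenever $x\ne y$. A basic problem is to determine which closed manifolds admit such a map.

Lewowicz [L] and Hiraide [H] classified expansive homeomorphisms of surfaces, and proved that $S^2$ has none. Artigue [A] recently showed that this rigidity disappears if one only asks that nontrivial continua be expanded: continuum-wise expansive homeomorphisms are $C^0$ dense on every closed surface. For expansivity itself, the known results in higher dimensions point the same way as the theorem on $S^2$.

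- An expansive $C^{1+\alpha}$ diffeomorphism of a closed 3-manifold without wandering points lives on $\mathbb T^3$ (Vieitez [V]).
- In dimension at least three, suppose that the topologically hyperbolic periodic points of an expansive homeomorphism are dense, and that one of them has codimension one. Then the manifold is a torus (Artigue, Brum and Potrie [ABP]).
- A closed 3-manifold with a quasi-Anosov diffeomorphism has infinite fundamental group. So does a closed 4-manifold with a quasi-Anosov diffeomorphism that is not Anosov (Rodriguez Hertz, Ures and Vieitez [RUV]; see also [FRH]).

Here a diffeomorphism $f$ of a closed manifold is *quasi-Anosov* if $\sup_{n\in\mathbb Z}|Df^nv|=\infty$ for every tangent vector $v\neq0$. By Mañé [M1], these maps form the $C^1$ interior of the set of expansive diffeomorphisms.

The known expansive maps of closed manifolds are derived from Anosov maps of infranilmanifolds, pseudo-Anosov maps, and the quasi-Anosov map of $\mathbb T^3\#\mathbb T^3$ found by Franks and Robinson [FR]; see the survey [Po]. To my knowledge, no expansive homeomorphism was known on any closed manifold of positive dimension with finite fundamental group. We show that such examples exist.

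**Theorem A.** *There are closed simply connected smooth 6-manifolds, of infinitely many homotopy types, that carry $C^\infty$ quasi-Anosov diffeomorphisms. A closed simply connected manifold with such a diffeomorphism exists in every dimension $n\ge6$, except possibly $n=7,8,11,13,17$.*

**Theorem B.** *Every finite group is the fundamental group of a closed manifold that carries a $C^\infty$ quasi-Anosov diffeomorphism.*

Each of these manifolds therefore has a nonempty $C^1$-open set of expansive diffeomorphisms. There are two further consequences.

- Every quasi-Anosov diffeomorphism is the restriction of another diffeomorphism to a hyperbolic set [M2]. So a hyperbolic set can be a closed simply connected manifold.
- Suspension gives an expansive flow on a closed 7-manifold with fundamental group $\mathbb Z$. In dimension three, an expansive flow forces the fundamental group to grow exponentially [Pa].

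Our examples are not Anosov and have wandering points. We do not decide whether any sphere admits an expansive homeomorphism.

**Method.** We glue tori carrying linear Anosov maps along invariant subtori, obtaining a space $X$ with normal crossings. Sections 3 and 4 show that such a space can be smoothed to a quasi-Anosov diffeomorphism of a manifold with the same fundamental group. Section 5 constructs a simply connected $X$. The key point is that twisting a gluing by the Anosov map itself can kill the whole fundamental group of the subtorus being glued.

The neck of Section 3 is an explicit version, in every odd dimension, of the Franks–Robinson connected sum. Gluing along submanifolds to control $\pi_1$ is inspired by Gompf's symplectic sums [G]. The torus bundles of Section 6 follow an idea of Gogolev, Ontaneda and Rodriguez Hertz [GORH].

## 2. Preliminaries

Call a diffeomorphism $f$ of a Riemannian manifold, compact or not, *uniformly quasi-Anosov* if for every $Q$ there is $n=n(Q)$ such that

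$$\max_{|j|\le n}|Df^jv|\ge Q|v|\qquad\text{for all tangent vectors }v. \tag{1}$$

This property passes to products. On a closed manifold it is equivalent to being quasi-Anosov, by compactness of the unit tangent bundle, and then (1) for a single $Q>1$ suffices.

Expansivity follows at once. By (1) with $Q=3$, we have $\max_{|j|\le n}d(f^jx,f^jy)\ge 2d(x,y)$ for all sufficiently close $x,y$. So if $s=\sup_j d(f^jx,f^jy)$ is small, then $s\ge2s$, and $x=y$.

Fix an odd integer $c\ge3$ and a prime $p\ge5$, and consider the polynomial

$$x^c-px^{c-1}-1 .$$

By Rouché's theorem it has $c-1$ roots in the open unit disc. The remaining root is a real number $\lambda>1$. The polynomial is irreducible, since a monic integer factor cannot have all its roots in the punctured open disc. It has no root in $(-\infty,0]$.

Let $A\in SL_c(\mathbb Z)$ be the inverse of its companion matrix. Then $A=e^L$ for a real matrix $L$. Choose linear coordinates $(x,y)\in\mathbb R\times\mathbb R^{c-1}$ in which

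$$L(x,y)=(-\kappa x,By),\qquad \kappa=\log\lambda,\qquad \langle By,y\rangle>0\ \text{ for }y\ne0 .$$

We use the Euclidean norm of these coordinates, and put $\Lambda=\max(\|A\|,\|A^{-1}\|)$.

Let $E=\mathbb R^c/\mathbb Z^c$. Since $|\det(A-I)|=p$, the fixed points of $A$ in $E$ form a cyclic group of order $p$. Let $\tau\in\mathbb R^c$ represent a generator. Then

$$(A-I)(\mathbb Z^c+\mathbb Z\,m\tau)=\mathbb Z^c\qquad\text{whenever }p\nmid m. \tag{2}$$

Throughout, $\chi:[0,\infty)\to[0,1]$ is a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

## 3. The neck

**Proposition 1.** *For every $\delta>0$ there are a Riemannian $c$-manifold $N$, a compact subset $K\cong S^{c-1}\times[0,1]$ and a diffeomorphism $h$ of $N$ with the following properties.*

1. *$N\setminus K$ consists of two ends, labelled $+$ and $-$. Each is identified with $\{w\in\mathbb R^c:|w|>\delta\}$ with its Euclidean metric.*
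2. *On the end labelled $\pm$, we have $h(w)=A^{\pm1}w$ and $h^{-1}(w)=A^{\mp1}w$ for $|w|>\Lambda\delta$.*
3. *$h$ is uniformly quasi-Anosov, with $n(Q)$ independent of $\delta$.*

*Proof.* It suffices to treat one value of $\delta$, since we may rescale the metric and the end coordinates together.

**Step 1: opening the saddle.** Choose a smooth odd function $a_0$ whose only zeros are $0$ and $\pm1$, such that $a_0(x)=x$ near $0$, $a_0'(1)<0$, and $a_0(x)=-\kappa x$ for $|x|\ge2$. Define a vector field on $\mathbb R^c$ by

$$V(x,y)=\Big(-\kappa x+\chi(|y|)\big(a_0(x)+\kappa x\big),\ \ By+\chi(|x|/2)\,\chi(|y|)\,(y-By)\Big).$$

It equals $L$ outside a compact set, and $V(w)=w$ on a small ball $|w|\le r_0$. Write tangent vectors as $(\xi,\eta)\in\mathbb R\times\mathbb R^{c-1}$. We need two facts about the derivative of the flow.

*(i) A vector based in the slab $|x|\le2$ whose forward orbit is bounded has $\eta=0$.*

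The slab is forward invariant. On it, $y$ satisfies an autonomous equation $\dot y=b_0(y)$, with $\langle b_0(y),y\rangle\ge\text{const}\cdot|y|^2$ for a positive constant. A solution is either $y=0$, where $Db_0=I$, or eventually stays in $|y|>2$, where $Db_0=B$. In both cases a nonzero $\eta$ grows without bound.

*(ii) Along a full orbit that avoids the ball $|w|<r_0$, only the zero vector has a bounded full orbit.*

Suppose first that the orbit is not contained in the slab. Then it enters the slab at some time, and at all earlier times $\dot\xi=-\kappa\xi$. At the entry time, backward boundedness gives $\xi=0$, and (i) gives $\eta=0$.

Suppose instead that the orbit stays in the slab. Then $\eta=0$ by (i). Also $y\to0$ in backward time, so $\dot x=a_0(x)$ for all sufficiently negative times. At those times, $|x|>1$ would make the backward orbit leave the slab, and $|x|<1$ would make it converge to the origin. So $x=\pm1$ and $\dot\xi=a_0'(1)\xi$. Backward boundedness gives $\xi=0$.

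**Step 2: gluing.** Let $e_1,\dots,e_c$ be the coordinate basis, with $e_1$ along the $x$-axis. Write points of $S^{c-1}$ as $\theta=(\theta',\theta'')\in\mathbb R^3\times\mathbb R^{c-3}$. Since $c$ is odd, there is an orthogonal complex structure $J$ on $\mathbb R^{c-3}$. Define skew-symmetric linear maps

$$J_1\theta=(e_1\times\theta',\,J\theta''),\qquad J_2\theta=(e_2\times\theta',\,0).$$

Because $J_ie_i=0$, the maps

$$T_1(\theta)=e^{3\theta_1J_1}\theta,\qquad T_2(\theta)=e^{-3\theta_2J_2}\theta$$

are diffeomorphisms of the sphere, and $T_i$ preserves the coordinate $\theta_i$. Put $\Psi_+=T_1$. Let $\Psi_-$ be the exchange of the first two coordinates, followed by $T_2$.

Take two copies $N_\pm$ of $\{|w|>r_0e^{-2}\}$. Form $N$ by identifying

$$r_0e^{t-1}\Psi_+^{-1}(\theta)\in N_+\quad\text{with}\quad r_0e^{-t-1}\Psi_-^{-1}(\theta)\in N_-\qquad(\theta\in S^{c-1},\ |t|<1).$$

The fields $V$ on $N_+$ and $-V$ on $N_-$ both equal $\partial_t$ on the overlap. They define a complete flow on $N$; let $h$ be its time-one map. Choose a metric that is Euclidean outside a compact set. Properties 1 and 2 then hold for large $\delta$.

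**Step 3: no tangencies.** In polar coordinates $w=e^s\theta$, the constant field $e_1$ is proportional to $(e_1-\theta_1\theta,\ \theta_1)$. Put $k_i=3(1-\theta_i^2)$. Differentiating $T_1$ and $T_2$, we find that in the coordinates $(\theta,t)$ the $x$-directions of $N_+$ and $N_-$ are spanned by

$$X_+=(e_1-\theta_1\theta+k_1J_1\theta,\ \theta_1),\qquad X_-=(-e_2+\theta_2\theta+k_2J_2\theta,\ \theta_2).$$

We claim that these vectors are everywhere independent. Suppose that $aX_++bX_-=0$ with $a^2+b^2=1$. Put

$$u=ae_1+be_2,\qquad \bar u=ae_1-be_2,\qquad \hat u=ak_1e_1+bk_2e_2 .$$

Then $\langle u,\theta\rangle=0$, and

$$\bar u-\langle\bar u,\theta\rangle\theta+(\hat u\times\theta',\ ak_1J\theta'')=0. \tag{3}$$

If $\theta''\ne0$, then $k_1>0$, and $\theta''$ and $J\theta''$ are independent. So (3) gives $a=0$ and $\langle\bar u,\theta\rangle=0$. Pairing (3) with $e_2$ now gives $b=0$, a contradiction.

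If $\theta''=0$, pair (3) with the unit vector $u\times\theta$. This gives

$$\langle\hat u,u\rangle=-\langle\bar u,u\times\theta\rangle\le1.$$

But $(\theta_1,\theta_2)=\rho(-b,a)$ for some $|\rho|\le1$, so

$$\langle \hat u,u\rangle=a^2k_1+b^2k_2=3(1-2\rho^2a^2b^2)\ge 3/2 .$$

This contradiction proves the claim.

**Step 4: conclusion.** Consider a vector whose full orbit under $Dh$ is bounded. Its orbit under the derivative of the flow is then bounded too. If its base orbit misses the overlap, the vector is zero by (ii).

Otherwise the base orbit crosses the overlap once, from $N_-$ to $N_+$. Apply (i) in $N_+$ for positive times and in $N_-$ for negative times. At the crossing, the vector is a multiple of both $X_+$ and $X_-$, so it is zero.

Finally, fix $Q$. Inequality (1) holds far out on the ends, because $A$ is hyperbolic. After increasing $n$, it holds on the remaining compact part by compactness. ∎

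For $s>\delta$, let $N(s)$ be the union of $K$ and the parts $|w|<s$ of both ends. Property 2 implies $h^{\pm1}(N(s))\subset N(\Lambda s)$.

## 4. Smoothing a configuration of tori

A *configuration* consists of finitely many copies $T$ of $E\times E$, called *planes*. Each has a map $F_T=A^{\pm1}\times A^{\pm1}$, where the two signs are independent. We require the following further data and conditions.

**(C1)** Each plane contains finitely many *lines*. A line $\ell=\alpha_\ell^{-1}(0)$ comes with a *normal coordinate* $\alpha_\ell:T\to E$ and a sign $\epsilon(\ell)=\pm1$. There is an affine isomorphism $(\beta_\ell,\alpha_\ell):T\to E\times E$ that conjugates $F_T$ to $A^{\pm1}\times A^{\epsilon(\ell)}$. Two lines of $T$ are disjoint or transverse, and no three meet. The intersection points, called *corners*, are fixed by $F_T$.

**(C2)** The lines are partitioned into pairs $\{\ell,\bar\ell\}$, lying in different planes, with $\epsilon(\bar\ell)=-\epsilon(\ell)$. Each pair is glued by an affine isomorphism that conjugates the dynamics and matches the corners bijectively.

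**(C3)** Each equivalence class of corners under the gluings consists of four corners, in four different planes.

**(C4)** If lines $m$ and $m'$ cross $\ell$ and $\bar\ell$ at matched corners, then $\alpha_{m'}=A^k\alpha_m$ on $\ell\cong\bar\ell$, for some $k\in\mathbb Z$.

Let $X$ be the glued space, which we assume connected. The maps $F_T$ define a homeomorphism $F$ of $X$. We call the images of lines *double lines* and the images of corners *quadruple points*.

**Theorem 2.** *For every configuration there are a closed connected smooth $2c$-manifold $M$, a $C^\infty$ quasi-Anosov diffeomorphism $f$ of $M$, and a map $\psi:M\to X$ with $\psi f\simeq F\psi$. The map $\psi$ induces an isomorphism on $\pi_1$ and a surjection on $\pi_2$.*

*Proof.* Let $N_0(r)$ be the union of two open $r$-balls of $\mathbb R^c$, labelled $+$ and $-$, joined at their centres. We first describe $X$ locally using factors $N_0(r)$, and then replace each such factor by a neck.

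**Step 1: coordinates at quadruple points.** A quadruple point $o$ lies on four double lines. On each of them choose, as a local coordinate centred at $o$, one of the two restricted normal coordinates appearing in (C4).

Suppose that $o$ is a corner of lines $\ell,m\subset T$. Let $C_{o,\ell},C_{o,m}:\mathbb R^c\to\mathbb R^{2c}$ be the linear parametrizations of $\ell$ and $m$ inverse to the chosen coordinates. They give a chart of $T$,

$$(\xi,\eta)\mapsto o+C_{o,\ell}\,\xi+C_{o,m}\,\eta. \tag{4}$$

The four charts (4) at $o$ identify a neighbourhood of $o$ in $X$ with $N_0(r)\times N_0(r)$. By (C2), in each factor $F$ acts by $A$ on one ball and by $A^{-1}$ on the other. We label the balls accordingly.

**Step 2: product neighbourhoods of the lines.** Fix a line $\ell\subset T$. Let $\mathcal C$ be the set of linear maps $C:\mathbb R^c\to\mathbb R^{2c}$ such that

$$DF_T\circ C=C\circ A^{\epsilon(\ell)},\qquad D\alpha_\ell\circ C\in\{e^{tL}:t\in\mathbb R\}.$$

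In the coordinates $(\beta_\ell,\alpha_\ell)$, this set is the product of a vector space and a one-parameter group. So any two of its elements are joined by a smooth path. By (C4), it contains $C_{o,m}$ whenever $m$ crosses $\ell$ at $o$.

Fix $C_*\in\mathcal C$. For each corner $o$ of $\ell$, choose a smooth path $\gamma_o:\mathbb R\to\mathcal C$ equal to $C_*$ on $(-\infty,1]$ and to $C_{o,m}$ on $[2,\infty)$. For small $\nu>0$, define a smooth map $C:\ell\to\mathcal C$ by

$$C(z)=\gamma_o(-\nu\log|z-o|)$$

in a fixed small coordinate ball about each corner $o$, and by $C=C_*$ elsewhere. Near $o$, the map $F$ changes $\log|z-o|$ by at most $\log\Lambda$. Hence $C(Fz)-C(z)$ is uniformly $O(\nu)$, and it vanishes near the corners.

The map

$$\Phi_\ell(z,w)=z+C(z)w\qquad(z\in\ell,\ |w|\text{ small})$$

parametrizes a tubular neighbourhood of $\ell$, and agrees with (4) near the corners. We have

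$$\Phi_\ell(Fz,A^{\epsilon(\ell)}w)-F_T\Phi_\ell(z,w)=\big(C(Fz)-C(z)\big)A^{\epsilon(\ell)}w .$$

For each line of $T$, multiply the right side by $\chi(|w|/\mu)$, regard it as a function of the point $\Phi_\ell(z,w)$, and add it to $F_T$. Call the resulting map $G_T$.

If $\mu$ is small enough in terms of $\nu$, the corrections have disjoint supports, and each support avoids the other lines. Their $w$-derivatives are $O(\nu)$, and their $z$-derivatives tend to zero with $\mu$. Along $\ell$, the derivative of $\Phi_\ell^{-1}$ is bounded independently of $\nu$.

Thus, taking first $\nu$ and then $\mu$ small, we make $G_T$ as $C^1$-close to $F_T$ as we wish. Fix these parameters so that every $G_T$ is an Anosov diffeomorphism. For all sufficiently small $|w|$,

$$G_T^{\,j}\,\Phi_\ell(z,w)=\Phi_\ell(F^jz,A^{j\epsilon(\ell)}w)\qquad(j=\pm1). \tag{5}$$

The maps $G_T$ define a homeomorphism $G$ of $X$. Scaling the corrections to zero gives a homotopy $G\simeq F$.

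**Step 3: the manifold.** Fix $r>0$ so small that the following hold, also for a slightly larger radius. The tubes $|w|<r$ are embedded and satisfy (5). Two tubes in a plane meet only in the boxes $|\xi|,|\eta|<r$ about their common corners. These boxes are disjoint, and on them both tube parametrizations agree with (4).

Then $X$ is covered by open sets of three kinds:

$$T\setminus\{\text{lines}\},\qquad(\ell\setminus\{\text{corners}\})\times N_0(r),\qquad N_0(r)\times N_0(r).$$

There is one set of the second kind for each double line, parametrized by $\Phi_\ell$ and $\Phi_{\bar\ell}$.

For $\delta\ll r$, take the neck of Proposition 1 and replace these sets by the following charts.

| Type | Chart | Model system containing the chart |
|---|---|---|
| 0 | $T$ minus the closed $\delta$-tubes | $(T,\ G_T)$ |
| 1 | $(\ell$ minus the closed $\delta$-balls at corners$)\times N(r)$ | $(\ell\times N,\ F\times h)$ |
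| 2 | $N(r)\times N(r)$ | $(N\times N,\ h\times h)$ |

Glue the charts by the same coordinate changes as in $X$, using the identity on shared neck factors. The result is a closed smooth manifold $M$. Indeed, it is also obtained by gluing along their faces the compact manifolds with corners

$$T\setminus\{\text{open }\delta\text{-tubes}\},\qquad(\ell\setminus\{\text{open }\delta\text{-balls}\})\times K,\qquad K\times K.$$

**Step 4: the diffeomorphism.** Call a point of a chart *safe* if its neck coordinates lie in $N(r/\Lambda)$ and it lies outside the closed $\Lambda\delta$-tubes (type 0) or $\Lambda\delta$-balls (type 1). For small $\delta$, the safe sets form an open cover of $M$.

Each model map sends its safe set into its chart. The model maps agree on overlaps of safe sets. To see this, note that a coordinate which is a neck coordinate in only one of the two charts satisfies $|w|>\Lambda\delta$. There $h$ is linear, and (5) applies. So the model maps define a smooth map $f:M\to M$. Their inverses define a smooth map in the same way.

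Given $n\ge1$, suppose that $\Lambda^{2n+4}\delta<r$, and put $s=\sqrt{r\delta}$. Every point lies in a chart in which its neck coordinates belong to $N(s)$ and in which it is outside the open $s$-tubes or $s$-balls. Its model iterates for $|j|\le n$ are then all safe. In particular $f$ is a diffeomorphism, and

> every orbit segment $(f^jx)_{|j|\le n}$, together with its derivatives, is computed in a single model.

Give the models their product metrics, using fixed flat metrics on the tori. The coordinate changes distort these metrics by at most a factor $C_0$. This constant is independent of $\delta$, because the maps $\Phi_\ell$ and the radius $r$ were fixed first, and neck factors are identified isometrically. A partition of unity gives a metric on $M$ within a factor $C_0$ of each model metric.

All the models are uniformly quasi-Anosov, with constants independent of $\delta$. Choose $n$ so that they all satisfy (1) with $Q=2C_0^2$, and then choose $\delta$ as above. Then $f$ satisfies (1) with $Q=2$, so it is quasi-Anosov.

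**Step 5: topology.** Map $N(r)$ onto $N_0(r)$ by collapsing $K$ to the centre and stretching each end radially onto a punctured ball, by a homeomorphism equal to the identity for $|w|\ge2\delta$. Apply this map to the normal coordinate in each tube and to both coordinates in each box. Extending by the identity gives a continuous surjection $\psi:M\to X$.

The fibres of $\psi$ are points and copies of $K$ and $K\times K$. They are simply connected, since $c\ge3$. In particular $M$ is connected.

Smale's Vietoris theorem [S] says, in particular, that a continuous surjection between compact connected polyhedra with locally contractible, simply connected fibres induces an isomorphism on $\pi_1$ and a surjection on $\pi_2$. This applies to $\psi$.

Finally, the uniform distance between $\psi f$ and $G\psi$ tends to zero with $\delta$. Sufficiently close maps into the fixed polyhedron $X$ are homotopic. So $\psi f\simeq G\psi\simeq F\psi$ for small $\delta$. ∎

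The map $f$ is not Anosov: a chart of type 2 contains hyperbolic fixed points of stable dimensions $2$ and $2c-2$.

## 5. A simply connected configuration

### 5.1. Construction

Let $t_i\in E$ be the class of $i\tau$, for $i=0,\dots,p-1$. These are distinct fixed points of $A$.

Consider the cube $[0,1]^p$, with directions numbered $0,\dots,p-1$. If an edge $e$ has direction $i$, let $e_0$ and $e_1$ be its endpoints with $i$-th coordinate $0$ and $1$. A *square* is a 2-dimensional face of the cube.

We use three kinds of planes. In each equation of a line, the left side is its normal coordinate.

- **For each vertex $v$**, take a plane $S_v$ with coordinates $(x,y)$ and map $A\times A^{-1}$. Its lines are $x-t_i=0$ and $y-t_i=0$, for all $i$.

- **For each edge $e$**, of direction $i$, take planes $P_e^+$ and $P_e^-$ with coordinates $(z_0,z_1)$. Their maps are $A\times A$ and $A^{-1}\times A^{-1}$ respectively. Their lines are $z_0=0$, $z_1=0$ and, for each $j\ne i$, the *$j$-th diagonal* $z_0+z_1+t_i-t_j=0$.

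- **For each square $q$ and each ordering $(i,j)$ of its two directions**, take the plane
$$R_{q,i,j}=\{(x_0,x_1,y_0,y_1)\in E^4:\ x_0+x_1=t_j-t_i,\ \ y_0+y_1=t_i-t_j\}.$$
Its map is $A$ on the $x$'s and $A^{-1}$ on the $y$'s. Its lines are $x_0=0$, $x_1=0$, $y_0=0$ and $y_1=0$.

The *untwisted gluings* are as follows. Let $e$ be an edge of direction $i$.

**(G1)** Let $v=e_a$. Glue the line $z_{1-a}=0$ of $P_e^+$ to the line $y=t_i$ of $S_v$, by $x=t_i+z_a$. Glue the line $z_{1-a}=0$ of $P_e^-$ to the line $x=t_i$ of $S_v$, by $y=t_i+z_a$. Label these two gluings $(v,i,+)$ and $(v,i,-)$.

**(G2)** Let $j\ne i$, let $q\supset e$ be the square with directions $i,j$, and let $b$ be the $j$-th coordinate of $e$. Glue the $j$-th diagonal of $P^+_e$ to the line $y_{1-b}=0$ of $R_{q,i,j}$, by $(x_0,x_1)=(z_0,z_1)$. Glue the $j$-th diagonal of $P^-_e$ to the line $x_{1-b}=0$ of $R_{q,j,i}$, by $(y_0,y_1)=(z_0,z_1)$.

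To *twist* a gluing of type (G1) means to replace $t_i+z_a$ by $t_i+Az_a$. Let $u_i$ be the $i$-th unit vector of the cube, and let $\mathbf 1=(1,\dots,1)$. Reading directions modulo $p$, we twist exactly the gluings

$$(\mathbf 0,0,+),\quad(u_i,i+1,+),\quad(\mathbf 1,0,-),\quad(\mathbf 1-u_i,i+1,-)\qquad(0\le i<p). \tag{6}$$

We check that this is a configuration. Conditions (C1) and (C2) follow directly from the formulas. Twisting does not change the matching of corners, since $A$ fixes every $t_i$. The classes of corners are of two kinds.

**(a)** For an edge $e$ of direction $i$, the class is
$$(t_i,t_i)\in S_{e_0},\qquad 0\in P_e^+,\qquad (t_i,t_i)\in S_{e_1},\qquad 0\in P_e^-.$$

**(b)** Let $e,e'$ be edges at a vertex $v$, with directions $i\ne j$, spanning a square $q$. Let $a,b$ be the $i$-th and $j$-th coordinates of $v$. The class consists of:

- the point $(t_j,t_i)$ of $S_v$;
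- the point $z_a=t_j-t_i$, $z_{1-a}=0$ of $P_e^+$;
- the point $x_{1-a}=y_{1-b}=0$ of $R_{q,i,j}$;
- the point $z_b=t_i-t_j$, $z_{1-b}=0$ of $P^-_{e'}$.

This proves (C3). For an untwisted gluing, (C4) holds with $k=0$. For a twisted gluing of sign $+$, it follows from $x-t_j=A(z_a+t_i-t_j)$, which holds for every $j$. The sign $-$ is the same with $y$ in place of $x$.

Let $X$ be the resulting space.

**Theorem 3.** *$X$ is simply connected.*

### 5.2. Two combinatorial facts

Let $\Delta$ be the dual square complex. It has a vertex for each plane, an edge for each gluing, and a quadrilateral for each quadruple point.

**Lemma 4.** *$\Delta$ is connected and simply connected.*

*Proof.* The quadrilateral of type (a) belonging to $e$ has $S_{e_0}$ and $S_{e_1}$ as opposite vertices. So the union of the quadrilaterals of type (a) deformation retracts to a copy of the 1-skeleton of the cube.

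The four quadrilaterals of type (b) at $R_{q,i,j}$ form a disc whose boundary runs once around $\partial q$. Thus $\Delta$ is homotopy equivalent to the 1-skeleton of the cube with two discs attached along the boundary of each square. This space is connected and simply connected. ∎

In particular $X$ is connected. Say that the gluing $(v,i,\pm)$ *lies in* a square if the edge at $v$ of direction $i$ does.

**Lemma 5.** *Each twisted gluing lies in a square in which no other twisted gluing lies.*

*Proof.* For $(u_i,i+1,+)$, take the square at $u_i$ with directions $i+1,i+2$. It contains neither $\mathbf 0$ nor any other $u_k$.

For $(\mathbf 0,0,+)$, take the square at $\mathbf 0$ with directions $0,2$. It contains no vertex $u_k+u_{k+1}$, since $p\ge5$.

The vertices of these squares have at most three nonzero coordinates, whereas $\mathbf 1$ and $\mathbf 1-u_k$ have at least four. So no twisted gluing of sign $-$ lies in them. For the gluings of sign $-$, use the antipodal squares. ∎

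### 5.3. Lifts

For each plane $T$, let $T_{\mathbb R}$ be the real affine plane, with its lines and corners, obtained by replacing $E$ by $\mathbb R$ and $t_i$ by the integer $i$ in the definitions. Multiplying every coordinate by $\tau$ gives a map

$$\rho_T:T_{\mathbb R}\to T\subset X .$$

It sends real lines into the corresponding lines, and real corners bijectively to corners. These maps are compatible with every untwisted gluing.

Let $\widetilde X\to X$ be the universal cover, with deck group $\Gamma$. By a *lift for $T$* we mean a lift of $\rho_T$ to $\widetilde X$. It selects a component of the preimage of $T$. Lifting loops in that component defines a homomorphism $\phi_T:\pi_1(T)\to\Gamma$. No base point is needed, because $\pi_1(T)$ is abelian.

Suppose that $T$ and $T'$ are glued along a line $\ell$, and that lifts for them take the same value at one corner of $\ell$. Then $\phi_T$ and $\phi_{T'}$ agree on $\pi_1(\ell)$.

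Call the gluing *good* if it is untwisted, or if $\pi_1(\ell)\to\pi_1(X)$ is trivial. Across a good gluing, lifts that agree at one corner of $\ell$ agree at all its corners. In the first case this follows from unique lifting along the real line. In the second case, all paths in $\ell$ with the same endpoints are homotopic in $X$.

A good gluing therefore gives a canonical bijection between the lifts for its two planes. If the four gluings at a quadruple point are good, the composite of the four bijections is the identity, as one sees by evaluating at that point. Hence:

> **(∗)** On a connected, simply connected subcomplex of $\Delta$ whose edges are all good, one can choose lifts that agree across every edge.

Given lifts, and $n\in\mathbb Z^c$, put $g_v(n)=\phi_{S_v}(n,0)$. Let $g_{e,a}(n)$ be the image under $\phi_{P_e^+}$ of the loop $n$ in the coordinate $z_a$. The images of $g_{e,0}$ and $g_{e,1}$ commute. We multiply these functions of $n$ pointwise.

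If the lifts agree across an untwisted gluing $(v,i,+)$, where $v=e_a$ and $e$ has direction $i$, then

$$g_{e,a}=g_v. \tag{7}$$

Let $e,e'$ be the two edges of direction $i$ in a square $q$. The diagonals of $P_e^+$ and $P_{e'}^+$ are glued to parallel lines of $R_{q,i,j}$. If the lifts agree across both gluings, then

$$g_{e,0}\,g_{e,1}^{-1}=g_{e',0}\,g_{e',1}^{-1}. \tag{8}$$

Exchanging $x$ with $y$ and $+$ with $-$ gives the same relations for the other sign.

### 5.4. A twist kills its line

**Lemma 6.** *If $\ell$ is the double line of a twisted gluing, then $\pi_1(\ell)\to\pi_1(X)$ is trivial.*

*Proof.* The two signs are treated identically, so let the gluing be $(v,i,+)$. Write $v=e_a$, where $e$ has direction $i$. Take a square $q$ given by Lemma 5, and let $j$ be its other direction.

**Choice of lifts.** Consider the fourteen planes belonging to $q$, to its edges and to its vertices. In each real plane, the lines that are glued to others among these fourteen bound a polygon. This is a quadrilateral in each of the four planes $S$ and the two planes $R$, and a triangle in each of the eight planes $P^\pm$.

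Under the untwisted formulas, these polygons form a connected closed surface with 14 faces, 24 edges and 12 vertices. Four vertices are of type (a) and eight are of type (b). The surface is therefore a sphere; in fact it is a cuboctahedron.

Its dual is a sphere in $\Delta$ with exactly one twisted edge. Removing this open edge and the two adjacent open quadrilaterals leaves a disc. By (∗), we can choose lifts for the fourteen planes that agree across the other 23 gluings.

The lifts for $S_v$ and $P_e^+$ then agree at both endpoints of the twisted side, because one can go around each endpoint through the other three gluings. These endpoints are $z_a=0$ and $z_a=t_j-t_i$.

**The untwisted relation still holds.** Let $v'$ and $w$ be the neighbours of $v$ in directions $i$ and $j$, and let $w'$ be the fourth vertex of $q$. Apply (8) to both pairs of opposite edges of $q$, and (7) to the untwisted gluings. This gives

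$$g_{e,a}\,g_{v'}^{-1}=g_w\,g_{w'}^{-1},\qquad g_w^{-1}g_v=g_{w'}^{-1}g_{v'} .$$

In the second equation we used that the two factors on each side commute. It follows that

$$g_{e,a}=g_w\,g_{w'}^{-1}\,g_{v'}=g_v. \tag{9}$$

**Comparison with the twist.** Let $\sigma,\sigma':\mathbb R^c\to\widetilde X$ be the lifts of the parametrizations

$$z\mapsto(t_i+z,\,t_i)\in S_v,\qquad z\mapsto(z_a=z,\ z_{1-a}=0)\in P_e^+$$

that are compatible with the chosen lifts along $\mathbb R\tau$. They agree at $0$, so the twisted gluing gives

$$\sigma'(z)=\sigma(Az)\qquad\text{for all }z\in\mathbb R^c.$$

They also agree at $(j-i)\tau$. By (9), both are equivariant under $\mathbb Z^c$ through the same homomorphism $g_v$. Thus $\sigma'(z)=\sigma(z)$ for every $z\in\mathbb Z^c$ and for $z=(j-i)\tau$.

For each such $z$, the vector $n=(A-I)z$ is integral, and

$$\sigma(z)=\sigma(Az)=\sigma(z+n)=g_v(n)\,\sigma(z).$$

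Deck transformations act freely, so $g_v(n)=1$. By (2), these vectors $n$ generate $\mathbb Z^c$. Hence $g_v$ is trivial, as required. ∎

### 5.5. Proof of Theorem 3

By Lemma 6, every gluing is good. By Lemma 4 and (∗), we can choose lifts for all the planes that agree across every gluing. Then (8) holds for every square. Relation (7) holds for every gluing $(v,i,+)$, since in the twisted case both sides are trivial.

Any two parallel edges of the cube are joined by a chain of squares. So $g_{e_0}g_{e_1}^{-1}$ depends only on the direction of $e$.

By (6) and Lemma 6, $g_{\mathbf 0}$ and all the $g_{u_i}$ are trivial. Hence $g_{e_0}g_{e_1}^{-1}$ is trivial in every direction, and so all the $g_v$ and $g_{e,a}$ are trivial. The same argument at the vertex $\mathbf 1$ applies to the other sign.

Thus $\phi_T$ is trivial for every plane $S_v$ and $P_e^\pm$. It is also trivial for each $R_{q,i,j}$, whose fundamental group is generated by those of its lines.

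Each chosen lift therefore determines a section of $\widetilde X\to X$ over its whole plane. Two such sections agree on a common double line, since the line is connected and they agree at a corner. They define a section over $X$, so $\Gamma$ is trivial. ∎

## 6. Proofs of the main theorems

Theorems 2 and 3 give, for every odd $c\ge3$ and every prime $p\ge5$, a closed simply connected $2c$-manifold $M=M_{c,p}$ with a quasi-Anosov diffeomorphism $f$.

**Lemma 7.** *The number $\lambda^2$ is an eigenvalue of $f^*$ on $H^2(M;\mathbb R)$, with algebraic multiplicity at least $p$.*

*Proof.* Let $X^1\subset X$ be the union of the double lines. Both $X^1$ and each $T\cap X^1$ consist of invariant copies of $E$ joined at finitely many fixed points. So the eigenvalues of $F^*$ on their cohomology are eigenvalues of exterior powers of $A^{\pm1}$. All of these have modulus at most $\lambda$.

Use the exact sequences of pairs and the isomorphism $H^*(X,X^1)\cong\bigoplus_TH^*(T,T\cap X^1)$. They show that the generalized $\lambda^2$-eigenspace of $H^2(X)$ is the direct sum of those of the groups $H^2(T)$. Each of the $p\,2^{p-1}$ planes $P^-_e$ contributes to this sum.

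Finally, $\psi$ is onto on $\pi_2$, and hence on $H_2$ by the Hurewicz theorem. So $\psi^*$ is injective on $H^2$, and it intertwines $F^*$ with $f^*$. ∎

**Lemma 8.** *For $1\le j\le p$ there is a principal $\mathbb T^{jc}$-bundle $Y\to M$ whose total space is simply connected and carries a quasi-Anosov diffeomorphism $\hat f$. Moreover $\hat f(y\cdot t)=\hat f(y)\cdot Ut$ for an automorphism $U$ of $\mathbb T^{jc}$.*

*Proof.* The minimal polynomial of $\lambda^2$ has degree $c$, because $\lambda$ is its own only conjugate outside the unit disc. This polynomial has no root on the unit circle. By Lemma 7, its $p$-th power divides the characteristic polynomial of $f^*$ on $H^2(M;\mathbb Q)$.

A composition series of the corresponding primary component gives an invariant rational subspace of dimension $k=jc$ on which $f^*$ is hyperbolic. Its intersection with the free abelian group $H^2(M;\mathbb Z)$ is a direct summand. A basis of this summand defines a class $\omega\in H^2(M;\mathbb Z^k)$ with $f^*\omega=U\omega$, where $U\in GL_k(\mathbb Z)$ is hyperbolic.

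Let $Y$ be the principal $\mathbb T^k$-bundle with Chern class $\omega$. The boundary map $\pi_2(M)=H_2(M)\to\mathbb Z^k$ is evaluation of $\omega$. It is onto, because the components of $\omega$ form a basis of a direct summand. So $Y$ is simply connected.

Principal torus bundles are classified by their Chern classes. Thus $f^*Y$ is smoothly isomorphic to the bundle obtained from $Y$ by applying $U$ to the structure group. This gives a diffeomorphism $\hat f$ covering $f$, with $\hat f(y\cdot t)=\hat f(y)\cdot Ut$.

A vector with bounded orbit under $D\hat f$ projects to a vector with bounded orbit under $Df$, so it is vertical. On the vertical bundle, trivialized by the torus action, $D\hat f$ acts by the hyperbolic matrix $U$. So the vector is zero. ∎

**Proof of Theorem A.** The manifolds $M_{3,p}$ have dimension 6, and $b_2(M_{3,p})\ge p$ by Lemma 7. They therefore have infinitely many homotopy types.

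Together with Lemma 8, the case $c=3$ gives every dimension $3m$ with $m\ge2$. The cases $c=5$ and $c=7$ give dimensions 10 and 14. Products give the dimensions $10+3m$ and $14+3m$ for $m\ge2$. These are all the integers $n\ge6$ other than $7,8,11,13,17$. ∎

**Proof of Theorem B.** Let $H$ be a finite group, and take $(Y,\hat f)$ from Lemma 8. Embed each cyclic subgroup $C\le H$ in the structure torus, so that it acts freely on $Y$. Some power of $U$ fixes all these finite subgroups pointwise. The same power $\varphi$ of $\hat f$ is quasi-Anosov and commutes with all these actions. Put

$$Y_C=\{\zeta:H\to Y\ :\ \zeta(ab)=a\cdot\zeta(b)\ \text{ for all }a\in C,\ b\in H\}\cong Y^{[H:C]} .$$

The group $H$ acts on $Y_C$ by right translation of the argument. This action commutes with the quasi-Anosov map $\zeta\mapsto\varphi\circ\zeta$. Evaluation at the identity shows that no nontrivial element of $C$ has a fixed point in $Y_C$.

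So $H$ acts freely on the closed simply connected manifold $\prod_CY_C$, and commutes with a quasi-Anosov diffeomorphism of it. The quotient has fundamental group $H$, and the induced diffeomorphism is quasi-Anosov. ∎

## References

[A] A. Artigue, *Generic surface homeomorphisms are almost continuum-wise expansive*, arXiv preprint, April 2025.

[ABP] A. Artigue, J. Brum, R. Potrie, *Local product structure for expansive homeomorphisms*, Topology Appl. 156 (2009); arXiv:0805.1493.

[FR] J. Franks, C. Robinson, *A quasi-Anosov diffeomorphism that is not Anosov*, Trans. Amer. Math. Soc. 223 (1976).

[FRH] T. Fisher, M. A. Rodriguez Hertz, *Quasi-Anosov diffeomorphisms of 3-manifolds*, Trans. Amer. Math. Soc. 361 (2009); arXiv:0709.0072.

[G] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[GORH] A. Gogolev, P. Ontaneda, F. Rodriguez Hertz, *New partially hyperbolic dynamical systems I*, Acta Math. 215 (2015).

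[H] K. Hiraide, *Expansive homeomorphisms of compact surfaces are pseudo-Anosov*, Osaka J. Math. 27 (1990).

[L] J. Lewowicz, *Expansive homeomorphisms of surfaces*, Bol. Soc. Brasil. Mat. 20 (1989).

[M1] R. Mañé, *Expansive diffeomorphisms*, in Dynamical Systems, Warwick 1974, Lecture Notes in Math. 468, Springer, 1975.

[M2] R. Mañé, *Quasi-Anosov diffeomorphisms and hyperbolic manifolds*, Trans. Amer. Math. Soc. 229 (1977).

[Pa] M. Paternain, *Expansive flows and the fundamental group*, Bol. Soc. Brasil. Mat. 24 (1993).

[Po] R. Potrie, *On the work of Jorge Lewowicz on expansive systems*, arXiv:1208.4394.

[RUV] J. Rodriguez Hertz, R. Ures, J. L. Vieitez, *On manifolds supporting quasi-Anosov diffeomorphisms*, C. R. Math. Acad. Sci. Paris 334 (2002); arXiv:math/0110123.

[S] S. Smale, *A Vietoris mapping theorem for homotopy*, Proc. Amer. Math. Soc. 8 (1957).

[V] J. L. Vieitez, *Lyapunov functions and expansive diffeomorphisms on 3D-manifolds*, Ergodic Theory Dynam. Systems 22 (2002).
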